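\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ddb}{i\partial\overline\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Noncollapsed almost Ricci-flat metrics on mapping tori with hyperbolic monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By gluing Milnor fibres of the $A_2$ singularity along a circle, we construct noncollapsed almost Ricci-flat metrics on bundles of quintic threefolds over $S^1$ whose monodromy acts on homology with exponential growth. Thus, in every dimension $n\geq 7$, a noncollapsed almost Ricci-flat manifold can fibre over a torus with simply connected fibre and still have no finite cover which is a nilpotent space.
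\end{abstract}

\maketitle

\section*{Introduction}

A basic problem about Ricci curvature is to decide which topological restrictions survive a small perturbation of the curvature condition. By the theorem of Cheeger and Gromoll (see \cite{CG1} and \cite{CG2}), a closed manifold with $\Ric\geq0$ is finitely covered by the product of a torus and a simply connected manifold, so its fundamental group acts on the higher homotopy groups through a finite quotient. For almost nonnegative \emph{sectional} curvature, Kapovitch, Petrunin and Tuschmann (in \cite{KPT}) proved that a finite cover fibres over a nilmanifold and is a \emph{nilpotent space}, i.e. its fundamental group is nilpotent and acts nilpotently on the higher homotopy groups. The second conclusion is an independent restriction, as it excludes bundles over the circle whose monodromy on homology has an eigenvalue off the unit circle. For Ricci curvature, Kapovitch and Wilking (in \cite{KW}) showed that the fundamental group is still virtually nilpotent, whereas the fibration theorem fails, by Anderson's collapsing examples (see \cite{An}). Fibration theorems can be recovered under additional hypotheses (see \cite{HHWZ} and \cite{W}).

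This note concerns the strongest perturbative condition on the Ricci tensor. A closed manifold is \emph{noncollapsed almost Ricci-flat} if it carries metrics $G_i$ with $\sup|\Ric(G_i)|\to0$, bounded diameter and volume bounded away from zero. In dimension four, Kapovitch and Lott (in \cite{KL}) proved that such a manifold admits a Ricci-flat metric if its fundamental group is infinite, so that nothing new can happen there. One is led to ask whether in higher dimensions this condition at least excludes monodromy of exponential growth, as almost nonnegative sectional curvature does. To our knowledge this question was open. The closest result we know of is due to Bru\`e, Naber and Semola (see \cite{BNS}), who realize the mapping classes of $S^3\times S^3$ by paths of metrics of positive Ricci curvature, in order to construct open manifolds with $\Ric\geq 0$. We show that the answer is negative.

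\begin{theorem*}
There is a quintic $Y_0\subset\mathbb P^4$ with a single singular point, of type $A_2$, and with singular Calabi-Yau metric $g_0$, for which the following holds. For every $A\in SL_2(\Z)$ there is a smooth bundle $M_A\to S^1$, whose fibre is a smooth quintic threefold $Y$ and whose monodromy on $H_3(Y;\Z)=\Z^2\oplus\Z^{202}$ is $A\oplus\mathrm{Id}$, such that for every $L>0$ the manifold $M_A$ carries metrics $G_i$ with
\[
\sup|\Ric(G_i)|\longrightarrow0,\qquad (M_A,G_i)\longrightarrow (Y_0,g_0)\times\R/L\Z,
\]
where the convergence is in the Gromov-Hausdorff sense and the volumes converge.

If $|\tr A|>2$, then for every $n\geq7$ no finite cover of the noncollapsed almost Ricci-flat manifold $M_A\times T^{n-7}$ is a nilpotent space. Moreover, the torsion subgroup of the third homology of the $m$-fold cyclic cover of $M_A$ has order $|2-\tr A^m|$.
\end{theorem*}

Since the limit does not depend on $A$, neither the eigenvalues of the monodromy nor the exponential growth rate of the torsion can be bounded in terms of the Ricci curvature, the diameter and the volume.

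The obstacle to overcome is that the monodromy must be carried out along a circle of fixed length. We confine it to a Milnor fibre of size $\e\ll1$ inside the quintic, but there the metric still changes by a definite factor, and this produces Ricci curvature of order one. The error can be removed by a linear problem on the Milnor fibre, provided that the Milnor fibre has no infinitesimal Ricci-flat deformations of fast decay. The $A_2$ singularity has this property, and at the same time its monodromy group is all of $SL_2(\Z)$.

In Section \ref{sec1} we construct a metric with Calabi-Yau fibres, whose Ricci curvature is bounded everywhere and small away from the Milnor fibres. The gluing of each single fibre follows a familiar scheme (see \cite{Ch}, \cite{Sp} and \cite{BR}), to which we add control of the dependence on the parameters. In Section \ref{sec2} we solve the linear problem, correct the metric and compute the monodromy.

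\section{The fibrewise Calabi-Yau metric}\label{sec1}

This section is devoted to the following statement. The quintics $Y_p$, the discriminant $\mathcal D$, the dilations $p\mapsto\e\cdot p$ and the weight function $\rho$ are defined in Subsection \ref{geom}.

\begin{proposition}\label{pre}
Let $\gamma:\R/L\Z\to\C^2\setminus\mathcal D$ be a smooth loop. For small $\e>0$, the total space $M$ of the family $Y_{\e\cdot\gamma(s)}$ carries a metric $G_\e$ with Ricci-flat fibres such that
\[
|\Ric(G_\e)|\leq C(\e/\rho)^{11/5},
\]
with $C$ independent of $\e$. As $\e\to0$, $(M,G_\e)$ converges to $(Y_0,g_0)\times\R/L\Z$ in the Gromov-Hausdorff sense, and the volumes converge.
\end{proposition}

We first describe the singularity and the compact family containing it. Throughout, $\Delta=\tr\nabla^2$.

\subsection{The geometry of the $A_2$ singularity}\label{geom}
For $p=(a,b)\in\C^2$ set
\[
f_p(z):=z_1^2+z_2^2+z_3^2+z_4^3+az_4+b,\qquad X_p:=\{f_p=0\}\subset\C^4,\qquad \Omega_p:=\operatorname{Res}(dz/f_p).
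\]
Outside $\mathcal D:=\{4a^3+27b^2=0\}$ the threefold $X_p$ is smooth and homotopy equivalent to $S^3\vee S^3$. The threefold $X_0$ is normal, and the link of its singular point is simply connected (see \cite{M} and \cite{AGV}). For $t>0$ we define the dilations
\[
t\cdot z:=(t^{d_j}z_j)_j,\qquad (d_1,d_2,d_3,d_4):=\left(\tfrac95,\tfrac95,\tfrac95,\tfrac65\right),\qquad t\cdot p:=(t^{12/5}a,\,t^{18/5}b).
\]
Then $f_{t\cdot p}(t\cdot z)=t^{18/5}f_p(z)$, and $\Omega_{t\cdot p}$ pulls back to $t^3\Omega_p$. By a theorem of Li and Sun (see \cite{LS}, and also \cite{CS}), $X_0$ has a Ricci-flat K\"ahler cone metric with these dilations, that is, one of the form $\ddb r^2$ with $r(t\cdot z)=t\,r(z)$.

Let $Y_p\subset\mathbb P^4$ be the closure of the zero set of
\[
F_p(x):=(1+x_4^2)(x_4^3+ax_4+b)+\sum_{j=1}^3(x_j^2+c_jx_j^5),
\]
where $c_1,c_2,c_3$ are general nonzero constants. The part of degree five is of Fermat type, so there are no singular points at infinity. The polynomial $F_0$ is a sum of four polynomials in separate variables, and each of them takes nonzero values at its nonzero critical points. Hence, for general $c_j$, the origin $o$ is the only singular point of $Y_0$. In the coordinates
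\[
z_j:=x_j\left(\frac{1+c_jx_j^3}{1+x_4^2}\right)^{1/2}\quad(j\leq3),\qquad z_4:=x_4,
\]
which do not depend on $p$, we have $F_p=(1+z_4^2)f_p(z)$. Thus $Y_p$ coincides with $X_p$ near $o$, and it is smooth for small $p\notin\mathcal D$. Its holomorphic volume form $\Theta_p:=\operatorname{Res}(dx/F_p)$ equals $U(z)\Omega_p$ near $o$, where $U$ is holomorphic and $U(0)=1$.

By \cite{EGZ} there is a bounded function $\phi_0$ on $Y_0$, smooth away from $o$, such that $\omega_0:=\omega_{FS}+\ddb\phi_0$ is a K\"ahler metric on $Y_0\setminus\{o\}$ with volume form proportional to $i\Theta_0\wedge\overline\Theta_0$. This is the metric $g_0$. We multiply all the forms $\Omega_p$ and $\Theta_p$ by one constant so that $\omega_0^3=i\Theta_0\wedge\overline\Theta_0$. The behaviour of $\omega_0$ at $o$ is given by the theorem of Hein and Sun, in the form extended by Zhang (see \cite[Theorem 1.4]{Z} and the discussion following it, as well as \cite{CSz}). In our case it reads as follows.

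\begin{theorem}[\cite{HS,Z}]\label{hs}
There are a Ricci-flat K\"ahler cone metric $\ddb r^2$ on $X_0$ with the above dilations, an automorphism $\sigma$ of the germ $(X_0,o)$ and a constant $\lambda>0$ such that $|\nabla^l(\sigma^*\omega_0-\ddb r^2)|\leq C_l\,r^{\lambda-l}$ for all $l\geq0$.
\end{theorem}

We need this statement in the given coordinates and at the level of potentials.

\begin{lemma}\label{pot}
The cone metric and $\lambda\in(0,3/5]$ can be chosen so that, near $o$,
\[
\omega_0=\ddb(r^2+\varphi_0),\qquad |\nabla^l\varphi_0|\leq C_l\,r^{2+\lambda-l}.
\]
In particular $(\ddb r^2)^3=i\Omega_0\wedge\overline\Omega_0$.
\end{lemma}

\begin{proof}
Lift $\sigma$ to an automorphism of $(\C^4,0)$. Its linear part preserves $\{z_1^2+z_2^2+z_3^2=0\}$, so its first three components have no term linear in $z_4$. Every nonlinear monomial has weight at least $12/5$. Therefore $t^{-1}\cdot\sigma(t\cdot z)=\sigma_0(z)+O(t^{3/5})$, where $\sigma_0$ is a linear automorphism of $X_0$ commuting with the dilations. Replacing $r$ by $r\circ\sigma_0^{-1}$ and decreasing $\lambda$, we may take $\sigma$ to be the identity.

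Decrease $\lambda$ further, so that no homogeneous harmonic function on the cone has degree in $(2,2+\lambda]$. Let $\psi$ be a bounded local potential of $\omega_0-\ddb r^2$. Since $\Delta\psi=O(r^\lambda)$, separation of variables gives $\psi=\varphi_0+\psi'$, where $\varphi_0$ is as in the statement and $\psi'$ is a finite sum of homogeneous harmonic functions of degrees in $[0,2]$. Then $\ddb\psi'=O(r^\lambda)$, which by homogeneity forces $\ddb\psi'=0$. The last claim follows by letting $r\to0$.
\end{proof}

We extend $r$ to a smooth positive homogeneous function on $\C^4\setminus\{0\}$. Using an equivariant retraction, we extend $\varphi_0$ to the part near $o$ of a dilation invariant neighbourhood of $X_0\setminus\{o\}$. A pluriharmonic function on the punctured germ is the real part of the restriction of a holomorphic function on $(\C^4,0)$, because the link is simply connected and $X_0$ is normal. Hence $\omega_{FS}$ has a local potential $\psi_{FS}$ with $\phi_0=r^2+\varphi_0-\psi_{FS}$ on $Y_0$ near $o$. Extending $\phi_0$ by this formula near $o$, and smoothly elsewhere, we obtain a closed $(1,1)$-form $\omega_{out}$ on a neighbourhood of $Y_0\setminus\{o\}$ in $\mathbb P^4$. It restricts to $\omega_0$ and equals $\ddb(r^2+\varphi_0)$ near $o$.

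We next fix the notation for the estimates. Choose an open set $P\Subset\C^2\setminus\mathcal D$ containing the loop $\gamma$. All constructions are made over a slightly larger set, so that they are uniform on $P$. Consider the families
\[
\mathcal X:=\{(z,p):p\in P,\ z\in X_p\},\qquad\mathcal Y_\e:=\{(x,p):p\in P,\ x\in Y_{\e\cdot p}\}.
\]
The map $z\mapsto\e\cdot z$ embeds any given compact subset of $\mathcal X$ into $\mathcal Y_\e$ for small $\e$. On $\mathcal X$ let $\rho$ be a smoothing of $1+r$. On $\mathcal Y_\e$ let $\rho$ be the corresponding smoothing of $\e+r$ near $o$, extended so as to be comparable to $1$ elsewhere. We write
\[
\theta:=1/\rho\ \text{ on }\mathcal X,\qquad\theta:=\e/\rho\ \text{ on }\mathcal Y_\e.
\]

Take a point of $\mathcal X$, or a point of $\mathcal Y_\e$ near $o$, and let $\rho_0,\theta_0$ be the values of $\rho,\theta$ there. The dilation by $\rho_0^{-1}$ takes the fibre through this point to $X_q$, where $q=\theta_0\cdot p$. The pair $(\rho_0^{-1}\cdot z,q)$ lies in a fixed compact set on which $d_zf_q\neq0$. Thus three of the coordinates of $\rho_0^{-1}\cdot z$, which we call $\zeta$, give together with $p$ a holomorphic chart of fixed size, and the fourth coordinate is a holomorphic function of $(\zeta,q)$ with uniform bounds. Away from $o$ we use affine coordinates in the same way. We call these the \emph{standard charts}.

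For a weight $w$, we say that a function is $O(w)$ if each of its derivatives in $(\zeta,p)$, including that of order zero, is bounded by a constant times $w$, uniformly in the chart and in $\e$. For tensors on the fibres we apply this to the components in the frame $\rho_0^{-1}\p_\zeta$. The spaces $C^{l,\alpha}_\beta$ are the usual H\"older spaces on a single fibre, with weight $\rho^\beta$.

Suppose that a function on the ambient space does not depend on $p$, and that its derivatives in the coordinates $\rho_0^{-1}\cdot z$ are bounded by multiples of $w$. In a standard chart its restriction $\psi$ depends on $p$ only through $q$. Hence, for a constant real vector field $\xi$ on $P$,
\begin{equation}\label{amb}
\xi\psi=O(w\,\theta^{12/5}),\qquad\text{and}\qquad \xi\psi=O(w\,\theta^{18/5})\quad\text{if }da(\xi)=0.
\end{equation}
The same holds, with $w=1$, for the transition functions between standard charts and for the coefficients of $\rho_0^{-3}\Omega$ and $\rho_0^{-3}\Theta$. By a partition of unity, $\xi$ therefore has a global lift which in every standard chart has the form
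\begin{equation}\label{lift}
W_\xi=\xi+O(\theta^{12/5})\p_\zeta,\qquad\text{and}\qquad W_\xi=\xi+O(\theta^{18/5})\p_\zeta\quad\text{if }da(\xi)=0.
\end{equation}

\subsection{Step 1}
We begin with the Ricci-flat metrics on the Milnor fibres, for which we use the following result.

\begin{theorem}[{\cite[Section 2]{CH}}]\label{ch}
Let $(X,\omega)$ be an asymptotically conical K\"ahler threefold and let $\beta\in(-6,-2)$. Then $\Delta:C^{l+2,\alpha}_{\beta+2}\to C^{l,\alpha}_\beta$ is an isomorphism. Moreover, for every $H\in C^\infty_\beta$ there is a unique $\varphi\in C^\infty_{\beta+2}$ such that $\omega+\ddb\varphi$ is K\"ahler and $(\omega+\ddb\varphi)^3=e^H\omega^3$.
\end{theorem}

For $r_0$ large, $r^2$ is strictly plurisubharmonic on $X_p\cap\{r\geq r_0\}$ for all $p\in P$. Let $\Phi'$ be the sum of a regularized maximum of $r^2$ and $2r_0^2$, equal to $r^2$ on $\{r\geq2r_0\}$, and of a small multiple of $|z|^2$ which is cut off in $\{3r_0\leq r\leq4r_0\}$. Then $\Phi'$ is independent of $p$, equals $r^2$ outside a compact set, and defines an asymptotically conical K\"ahler metric on each $X_p$. In the standard charts at large distance, its Ricci potential is a function of $(\zeta,q)$ which vanishes at $q=0$. Consequently
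\[
\log\frac{i\Omega_p\wedge\overline\Omega_p}{(\ddb\Phi')^3}=O(\rho^{-12/5}).
\]
Theorem \ref{ch} gives a function $\varphi_\infty$, of class $C^\infty_{-2/5}$ on each fibre, such that $\Phi:=\Phi'+\varphi_\infty$ satisfies
\begin{equation}\label{macone}
(\ddb\Phi)^3=i\Omega_p\wedge\overline\Omega_p\qquad\text{on }X_p.
\end{equation}
If we identify nearby fibres by the flows of the lifts \eqref{lift}, the equation depends smoothly on $p$ as a map $C^{l+2,\alpha}_{-2/5}\to C^{l,\alpha}_{-12/5}$, and its linearization is invertible. By the implicit function theorem and uniqueness, $\varphi_\infty=O(\rho^{-2/5})$, including the derivatives in $p$. We set $\omega_\infty:=\ddb\Phi$ on the total space $\mathcal X$.

In the direction of $b$ the decay is better. Let $da(\xi)=0$. Differentiating \eqref{macone} in a standard chart gives $\Delta(\xi\Phi)=O(\rho^{-18/5})$. By \eqref{lift} we have $W_\xi\Phi-\xi\Phi=O(\rho^{-8/5})$, so that $\Delta(W_\xi\Phi)=O(\rho^{-18/5})$. Since $W_\xi\Phi$ tends to zero at infinity, Theorem \ref{ch} and the maximum principle show that
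\begin{equation}\label{bdecay}
W_\xi\Phi\in C^\infty_{-8/5}(X_p)\qquad\text{if }da(\xi)=0.
\end{equation}

\subsection{Step 2}
We now glue these metrics into the quintics. Let $r_\e:=\e^{1-\lambda/5}$ and $\chi_\e:=\chi(r/r_\e)$, where $\chi$ is a smooth function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Near $o$ define
\[
\tilde\omega:=\ddb\Big(\e^2\Phi'(\e^{-1}\cdot z)+(1-\chi_\e)\,\e^2\varphi_\infty(\e^{-1}\cdot z,p)+\chi_\e\varphi_0\Big).
\]
This agrees with $\omega_{out}$ where $r\geq2r_\e$, so it extends to a closed $(1,1)$-form on $\mathcal Y_\e$. For small $\e$ it is positive on the fibres, and uniformly comparable there to $\rho_0^2\ddb|\zeta|^2$ in the standard charts.

Consider the fibrewise Ricci potential $H:=\log(i\Theta\wedge\overline\Theta/\tilde\omega^3)$. For $r\leq r_\e$ it equals $\log|U|^2=O(\rho^\lambda)$. For $r_\e\leq r\leq2r_\e$, comparison with the cone gives $H=O(\rho^\lambda+\theta^{12/5})$. On the rest of $\mathcal Y_\e$ it is a function of $(\zeta,q)$ which vanishes at $q=0$, hence it is $O(\theta^{12/5})$. Altogether
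\begin{equation}\label{error}
H=O(\eta\,\theta^{11/5}),\qquad\text{where}\quad\eta:=r_\e^\lambda\,(r_\e/\e)^{11/5}+(\e/r_\e)^{1/5}\longrightarrow0\quad\text{as }\e\to0.
\end{equation}

\begin{lemma}\label{lin}
For small $\e$, every function $\phi$ on a fibre of $(\mathcal Y_\e,\tilde\omega)$ and every $c\in\R$ satisfy
\[
\|\phi\|_{C^{l+2,\alpha}_{-1/5}}+|c|\leq C_l\Big(\|\Delta\phi-c\|_{C^{l,\alpha}_{-11/5}}+\Big|\int\phi\,\tilde\omega^3\Big|\Big),
\]
with $C_l$ independent of $\e$ and $p$.
\end{lemma}

\begin{proof}
Integration bounds $|c|$, since $\rho^{-11/5}$ has bounded integral. So we may assume that $c=0$ and that $\phi$ has mean zero. By the Schauder estimates it suffices to bound $\sup\rho^{1/5}|\phi|$. If this fails, there are $\e_j\to0$, $p_j\to p$ and functions $\phi_j$ of mean zero such that $\sup\rho^{1/5}|\phi_j|=1$ and $\Delta\phi_j\to0$ in $C^{0,\alpha}_{-11/5}$. Rescale at a point where the supremum is attained. A subsequence converges to a nonzero harmonic function on one of three spaces.

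On $X_p$ the limit tends to zero at infinity, contradicting the maximum principle. On $X_0\setminus\{o\}$ it is bounded by $Cr^{-1/5}$, and comparison with the harmonic functions $\delta(1+r^{-4})$, $\delta\to0$, shows that it vanishes. On $Y_0\setminus\{o\}$ it has mean zero and is $O(r^{-1/5})$ near $o$. Integration by parts then produces no boundary term, so the limit is constant, hence zero.
\end{proof}

On each fibre we solve
\begin{equation}\label{ma}
\log\frac{(\tilde\omega+\ddb\phi)^3}{\tilde\omega^3}-c=H,\qquad\int\phi\,\tilde\omega^3=0
\end{equation}
for $(\phi,c)$. By \eqref{error}, $\|H\|_{C^{0,\alpha}_{-11/5}}\leq C\eta\,\e^{11/5}$. On a ball of radius $o(\e^{11/5})$ in $C^{2,\alpha}_{-1/5}$, the nonlinear part $Q$ of the left hand side satisfies
\[
\|Q(\phi)-Q(\phi')\|_{C^{0,\alpha}_{-11/5}}\leq C\e^{-11/5}\big(\|\phi\|+\|\phi'\|\big)\|\phi-\phi'\|.
\]
Lemma \ref{lin} and the contraction principle give a solution with $\|\phi\|+|c|\leq C\eta\,\e^{11/5}$. By the Schauder estimates the same bound holds in each $C^{l,\alpha}_{-1/5}$. The solution of \eqref{ma} is unique, so it depends smoothly on $p$ by the implicit function theorem.

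To estimate this dependence, apply $W_\xi$ to \eqref{ma}. In a standard chart the logarithm is a function of $(\zeta,p,\rho_0^{-2}\p_\zeta\overline\p_\zeta\phi)$ with bounded derivatives, and it vanishes when the last argument does. Therefore $\frac12\Delta'(W_\xi\phi)-\xi c$ has norm at most $C_l\,\eta\,\e^{11/5}$ in $C^{l,\alpha}_{-11/5}$. Here $\Delta'$ is the Laplacian of the solution, which differs from $\Delta$ by an operator of norm $O(\eta)$. The normalization gives the same bound for $\int(W_\xi\phi)\,\tilde\omega^3$. By Lemma \ref{lin} and the Schauder estimates, $W_\xi\phi$ satisfies the same bounds as $\phi$. Induction on the number of derivatives in $p$ now yields
\[
\phi=O(\eta\,\rho^2\theta^{11/5}).
\]

Set $\omega_\e:=\tilde\omega+\ddb\phi$ on the total space $\mathcal Y_\e$. Taking \eqref{amb} into account, we have proved the following.

\begin{lemma}\label{fam}
Let $\omega$ denote either $\omega_\infty$ or $\omega_\e$.
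\begin{enumerate}
\item[(i)] The form $\omega$ is closed and of type $(1,1)$. On each fibre it is K\"ahler, with volume form a constant multiple of $i\Omega\wedge\overline\Omega$, respectively $i\Theta\wedge\overline\Theta$.
\item[(ii)] In each standard chart $\omega=\rho_0^2\,\ddb\psi$, where $\psi=O(1)$, the matrix $(\psi_{j\bar l})$ of second derivatives in $\zeta$ is uniformly positive, and $d_p\psi=O(\theta^{11/5})$.
\item[(iii)] As $\e\to0$, $\e^{-2}\omega_\e\to\omega_\infty$ smoothly on compact subsets of $\mathcal X$, and $\omega_\e\to\omega_0$ smoothly on compact subsets of $(Y_0\setminus\{o\})\times P$.
\end{enumerate}
\end{lemma}

\subsection{Step 3}
It remains to choose the direction orthogonal to the fibres. We use the horizontal lifts of Siu and Schumacher (see \cite{Sch}). Let $\omega$ be as in Lemma \ref{fam}, and let $g$ be the Riemannian metric it defines on the fibres. A tangent vector $\xi$ of $P$ has a unique lift $V_\xi$ such that $\omega(V_\xi,\cdot)$ vanishes on the fibre. Let $k_\xi$ be the derivative of $g$ along $V_\xi$, a symmetric tensor on the fibre.

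If $\xi=\p_t+\p_{\bar t}$, with $\p_t$ a constant field of type $(1,0)$, then $V_\xi=v+\bar v$, where in a standard chart
\begin{equation}\label{hor}
v=\p_t+v^j\p_{\zeta_j},\qquad v^j=-\psi^{\bar lj}\psi_{t\bar l}=O(\theta^{11/5}).
\end{equation}
The functions $\mu^j_{\bar l}:=\p_{\bar l}v^j$ are the components of a tensor $\mu$ on the fibre.

\begin{lemma}\label{tt}
The only nonzero components of $k_\xi$ are $(k_\xi)_{\bar l\bar m}=2g_{j\bar m}\mu^j_{\bar l}$ and their conjugates. Moreover $\tr k_\xi=0$ and $\dv k_\xi=0$.
\end{lemma}

\begin{proof}
By Cartan's formula, $\mathcal L_v\omega$ vanishes on the fibre. Its $(1,1)$ part says that $\mathcal L_vg$ has no mixed components, and its $(0,2)$ part says that $g_{j\bar m}\mu^j_{\bar l}$ is symmetric. This gives the formula for $k_\xi$ and the vanishing of its trace. Let $D:=\log\det(\psi_{j\bar l})$. Since $v$ preserves the volume form of the fibres,
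\[
\p_tD+v^j\p_jD+\p_jv^j=0.
\]
By Lemma \ref{fam}(i), $D$ is the sum of a pluriharmonic function and a function of $p$. Applying $\p_{\bar l}$ therefore gives $\mu^j_{\bar l}\,\p_jD+\p_j\mu^j_{\bar l}=0$, which is $\nabla_j\mu^j_{\bar l}=0$.
\end{proof}

Let $M:=\gamma^*\mathcal Y_\e$, and let $V$ be the lift of $\p_s$ given by $V_{\gamma'(s)}$. We define $G_\e$ to be the metric which equals $g$ on the fibres and has $V$ as unit normal. Identifying nearby fibres by the flow of $V$, we have $G_\e=ds^2+g_s$ and $\p_sg_s=k:=k_{\gamma'(s)}$. The same definition gives a metric $G_\infty$ on $\gamma^*\mathcal X$.

For a metric $N^2ds^2+g_s$, with unit normal $\nu=N^{-1}\p_s$ and second fundamental form $K=\frac1{2N}\p_sg_s$, the Gauss, Codazzi and Riccati equations give
\begin{equation}\label{adm}
\begin{aligned}
\Ric(\nu,\nu)&=-N^{-1}\Delta N-N^{-1}\p_s\tr K-|K|^2,\\
\Ric(\nu,\cdot)|_{\text{fibre}}&=\dv K-d\tr K,\\
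\Ric|_{\text{fibre}}&=\Ric(g_s)-N^{-1}\nabla^2N-N^{-1}\p_sK+2K\circ K-(\tr K)K.
\end{aligned}
\end{equation}
By Lemma \ref{tt}, for $G_\e$ and $G_\infty$ these three components are
\begin{equation}\label{ric}
-\tfrac14|k|^2,\qquad0,\qquad S:=\tfrac12(k\circ k-\p_sk).
\end{equation}
Lemma \ref{fam}(ii) and \eqref{hor} show that $k$ and $\p_sk$ are $O(\theta^{11/5})$. This proves the curvature estimate of Proposition \ref{pre}.

By Lemma \ref{fam}(iii), $G_\e$ converges smoothly to $ds^2+g_0$ away from $\{o\}\times\R/L\Z$. Fix a small $\delta>0$ and let $\e\ll\delta$. The region $\{r\leq\delta\}$ has volume at most $C\delta^6$, and its fibres have diameter at most $C\delta$. Two points of its boundary lying over $s_1$ and $s_2$ can be joined inside the boundary by a path of length at most $(1+o(1))\operatorname{dist}(s_1,s_2)+C\delta$, while every path joining them has length at least $\operatorname{dist}(s_1,s_2)$. So deleting this region changes distances by at most $C\delta+o(1)$. The same is true in the limit space. Letting $\e\to0$ and then $\delta\to0$ completes the proof of Proposition \ref{pre}.

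\begin{remark}
The metrics $G_\e$ are not yet almost Ricci-flat. On the region where $\rho$ is comparable to $\e$, the components \eqref{ric} converge to those of $G_\infty$, and $k$ does not vanish identically there if the monodromy is nontrivial.
\end{remark}

\section{Solving the linearized equation on the Milnor fibre and correcting to an almost Ricci-flat metric}\label{sec2}

We first show that the error \eqref{ric} can be cancelled to first order on each Milnor fibre. We then transfer this correction to $M$ and conclude the proof of the Theorem.

\subsection{Solving the linearized equation}
Fix $p\in P$, and let $g$ be the Ricci-flat metric on $X_p$. For a symmetric $2$-tensor $h$, set $Bh:=\dv h-\frac12d\tr h$, and let $\Delta_Lh=\Delta h+2\mathring Rh$ be the Lichnerowicz Laplacian. Since $g$ is Ricci-flat,
\begin{equation}\label{dric}
D\Ric(h)=-\tfrac12\Delta_Lh+\tfrac12\mathcal L_{(Bh)^\sharp}\,g,\qquad B(\Delta_Lh)=\Delta(Bh).
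\end{equation}
The following lemma is where the choice of the singularity matters.

\begin{lemma}\label{ker}
If a symmetric $2$-tensor $\kappa\in C^\infty_{-19/5}(X_p)$ satisfies $\Delta_L\kappa=0$, then $\kappa=0$.
\end{lemma}

\begin{proof}
Such a tensor is in $L^2$. We shall determine the whole $L^2$ kernel $\mathcal K$ of $\Delta_L$, and show that its nonzero elements decay more slowly.

The Lichnerowicz Laplacian commutes with parallel bundle maps, and on forms it agrees up to sign with the Hodge Laplacian (see \cite{SW}). Send the Hermitian part $\kappa'$ of a symmetric tensor to the $2$-form $\kappa'(J\cdot,\cdot)$, and let the anti-Hermitian part act as a derivation on $\operatorname{Re}\Omega_p$. This defines an injective parallel map $S^2\to\Lambda^2\oplus\Lambda^3$. Hence $\mathcal K$ injects into the sum $\mathcal H^2\oplus\mathcal H^3$ of the spaces of $L^2$ harmonic forms. On an asymptotically conical six-manifold,
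\[
\mathcal H^2\cong H^2_c,\qquad\mathcal H^3\cong\operatorname{Im}(H^3_c\to H^3)
\]
(see \cite[Theorem 1A]{HHM}). Here $H^2_c(X_p)\cong H_4(X_p)=0$ and $b_3(X_p)=2$, so $\dim_\R\mathcal K\leq2$.

Let $v$ and $\mu$ be given by \eqref{hor} with $\p_t=\p_b$. By \eqref{lift} and \eqref{bdecay}, the coefficients $v^j$ and all their derivatives in $\zeta$ are bounded by multiples of $\rho^{-18/5}$. Thus $\mu\in C^\infty_{-18/5}\subset L^2$. The tensors $k_\xi$ with $da(\xi)=0$ are derivatives of families of Ricci-flat metrics, so they belong to $\mathcal K$ by Lemma \ref{tt} and \eqref{dric}. Their pointwise norm is a fixed constant times $|\xi||\mu|$. It is therefore enough to show that $\rho^{19/5}|\mu|$ is unbounded. Indeed, these tensors then span $\mathcal K$, and none of them except zero lies in $C^\infty_{-19/5}$.

Suppose that $|\mu|\leq C\rho^{-19/5}$, and consider the functions $Z_j:=v(z_j)$ on $X_p$, for $j=1,\dots,4$. By \eqref{amb} and the bound on $v^j$, we have $Z_j\in C^\infty_{d_j-18/5}$. Since $z_j$ is holomorphic on $\mathcal X$ and $v$ is tangent to $\mathcal X$,
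\[
\overline\p Z_j=dz_j\circ\mu,\qquad\sum_{j=1}^4Z_j\,\frac{\p f_p}{\p z_j}=-1.
\]
The functions $T^{18/5-d_j}Z_j(T\cdot z)$, defined on $X_{T^{-1}\cdot p}$, are bounded with all derivatives on compact subsets of $\C^4\setminus\{0\}$, uniformly as $T\to\infty$. Their $\overline\p$ is bounded there by $CT^{-1/5}$. Along a subsequence they converge to holomorphic functions $Z_j^\infty$ on $X_0\setminus\{o\}$ with $\sum_jZ_j^\infty\,\p f_0/\p z_j=-1$. As $X_0$ is normal, these functions extend holomorphically across $o$. All the derivatives $\p f_0/\p z_j$ vanish at $o$, which is a contradiction.
\end{proof}

Now let $p=\gamma(s)$, and let $k$ and $S$ be the tensors of \eqref{ric} for the metric $G_\infty$. For a function $u$ and a symmetric $2$-tensor $h$ on $X_{\gamma(s)}$, define
\[
E_s(u,h):=\Big(-\Delta u-\tfrac14|k|^2,\ \ D\Ric(h)-\nabla^2u+S\Big).
\]

\begin{lemma}\label{solve}
For each $s$ there are $\beta\in(-1/5,0)$ and $u,h\in C^\infty_\beta(X_{\gamma(s)})$ such that $E_s(u,h)=0$.
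\end{lemma}

\begin{proof}
Since $|k|^2\in C^\infty_{-22/5}$, Theorem \ref{ch} gives $u\in C^\infty_{-12/5}$ with $\Delta u=-\frac14|k|^2$. Then $\nabla^2u-S\in C^\infty_{-11/5}$.

For $\beta$ outside a discrete set, the image of $\Delta_L:C^{2,\alpha}_\beta\to C^{0,\alpha}_{\beta-2}$ is the annihilator of the kernel of $\Delta_L$ in $C^\infty_{-4-\beta}$ (see \cite{LM} and \cite{Ma}). Choose such a $\beta$ in $(-1/5,0)$. Then $-4-\beta<-19/5$, so the operator is surjective by Lemma \ref{ker}. As $\beta-2>-11/5$, we find $h\in C^\infty_\beta$ with
\[
-\tfrac12\Delta_Lh=\nabla^2u-S.
\]

By \eqref{dric}, it remains to show that $Bh=0$. The mixed components of $\Ric(G_\infty)$ vanish, so the part of the contracted Bianchi identity for $G_\infty$ tangent to the fibre reads $\dv S=\frac12d\big(\tr S-\frac14|k|^2\big)$. Hence
\[
BS=-\tfrac18d|k|^2=\tfrac12d\Delta u=B(\nabla^2u).
\]
Therefore $\Delta(Bh)=0$, and $|Bh|^2$ is subharmonic. It tends to zero at infinity, so it vanishes.
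\end{proof}

We only need an approximate version of this solution, with compact support.

\begin{lemma}\label{cut}
For every $\delta>0$ there are a function $u$ and a fibrewise symmetric $2$-tensor $h$, both smooth and compactly supported on $\gamma^*\mathcal X$, such that $|E_s(u,h)|\leq\delta$ on $X_{\gamma(s)}$ for all $s$.
\end{lemma}

\begin{proof}
Fix $s_0$, and cut off the solution of Lemma \ref{solve} in the region $\{T\leq\rho\leq2T\}$. The resulting pair has $|E_{s_0}|\leq CT^{\beta-2}$, which is less than $\delta/2$ for large $T$. Extend it smoothly, with compact support, to the nearby fibres. Then $|E_s|\leq\delta$ for $s$ near $s_0$. On a large compact set this holds by continuity, and outside it because $k$ and $S$ decay uniformly in $s$. Finally, $E_s$ is affine in $(u,h)$ and does not differentiate them with respect to $s$. So the bound is preserved when finitely many such pairs are combined by a partition of unity on the circle.
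\end{proof}

\begin{remark}
The slow decay of the kernel is what makes the equation solvable with a decaying $h$. On the Eguchi-Hanson space, for example, the $L^2$ kernel of $\Delta_L$ decays like $r^{-4}$ in real dimension four, and it is responsible for Biquard's obstruction to the desingularization of Einstein orbifolds (see \cite{B}).
\end{remark}

\subsection{Correcting to an almost Ricci-flat metric}
Fix $\delta>0$ and take $(u,h)$ from Lemma \ref{cut}. For small $\e$ we regard them as defined on $M$, by means of the map $z\mapsto\e\cdot z$. Write $G_\e=ds^2+\e^2\hat g_s$, using the flow of $V$ as before, and define
\[
G_\e':=(1+\e^2u)^2ds^2+\e^2(\hat g_s+\e^2h).
\]
This is a global metric on $M$, for which $V$ is still orthogonal to the fibres.

Choose $T$ so large that $u$ and $h$ are supported in the compact set $\Sigma:=\{\rho\leq T\}\subset\gamma^*\mathcal X$, and that the bound of Proposition \ref{pre} is at most $\delta$ outside the image of $\Sigma$. There $G'_\e=G_\e$, and so $|\Ric(G_\e')|\leq\delta$.

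On $\Sigma$, Lemma \ref{fam}(iii) shows that $\hat g_s$ and $V$ converge smoothly to the corresponding objects of $G_\infty$. In the next computation $O(\e^2)$ refers to fixed norms on $\Sigma$, with constants depending on $u$ and $h$. Let $\hat k:=\p_s\hat g_s$. The second fundamental form of the fibres for $G_\e'$ is $K=\e^2\big(\frac12\hat k+O(\e^2)\big)$. For every small $\e$ we have, exactly,
\[
\Ric(\hat g_s)=0,\qquad\tr\hat k=0,\qquad\dv\hat k=0.
\]
Substituting in \eqref{adm}, and taking all operators with respect to $\hat g_s$, we find
\[
\begin{aligned}
\Ric(\nu,\nu)&=-\Delta u-\tfrac14|\hat k|^2+O(\e^2),\\
\Ric(\nu,\cdot)|_{\text{fibre}}&=O(\e^2),\\
\e^{-2}\Ric|_{\text{fibre}}&=D\Ric(h)-\nabla^2u+\tfrac12(\hat k\circ\hat k-\p_s\hat k)+O(\e^2).
\end{aligned}
\]
A vector tangent to the fibre and of unit length for $G'_\e$ has length $(1+o(1))\e^{-1}$ for $\hat g_s$. So in an orthonormal frame the mixed components of the Ricci tensor are $O(\e)$, and the other components converge uniformly on $\Sigma$ to those of $E_s(u,h)$. It follows that
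\[
\limsup_{\e\to0}\ \sup_M|\Ric(G'_\e)|\leq\delta.
\]
Moreover $G_\e'$ is $(1+O(\e^2))$-bi-Lipschitz to $G_\e$, and the diffeomorphism type of the bundle $M\to S^1$ does not depend on small $\e$, by Ehresmann's theorem. Taking $\delta_i\to0$ and then $\e_i$ small enough, we obtain metrics $G_i$ on $M$ with $\sup|\Ric(G_i)|\to0$ and with the same limit as in Proposition \ref{pre}.

We finally choose the loop. The group $H_3(X_p;\Z)$ has a basis of two vanishing spheres $e_1,e_2$ with intersection number $\pm1$. The group $\pi_1(\C^2\setminus\mathcal D)$ is generated by two loops whose monodromies are the Dehn twists along these spheres (see \cite{AGV}). They act on the third homology of the smooth quintic $Y$, which is $\Z^{204}$, by the Picard-Lefschetz formula $x\mapsto x\pm\langle x,e_j\rangle e_j$. Since the intersection form is unimodular on $\Lambda:=\Z e_1\oplus\Z e_2$, we have $H_3(Y;\Z)=\Lambda\oplus\Lambda^\perp$. The two twists act trivially on $\Lambda^\perp$, and on $\Lambda$ they act by elementary matrices which generate $SL_2(\Z)$. Hence for every $A\in SL_2(\Z)$ there is a loop $\gamma$ with monodromy $A\oplus\mathrm{Id}$, and we let $M_A$ be the corresponding bundle.

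Suppose that $|\tr A|>2$. The quintic is simply connected, so $\pi_1(M_A)=\Z$ and the universal cover of $M_A$ is $Y\times\R$. The Hurewicz map $\pi_3(Y)\to H_3(Y;\Z)$ is surjective and equivariant. Every subgroup of finite index in $\pi_1(M_A\times T^{n-7})$ contains a nonzero power of the generator of $\pi_1(M_A)$, and no nonzero power of $A$ is unipotent. Thus no such subgroup acts nilpotently on $\pi_3$. For the $m$-fold cyclic cover $M_A^{(m)}$, the Wang sequence gives
\[
0\longrightarrow\operatorname{coker}(A^m-\mathrm{Id})\oplus\Z^{202}\longrightarrow H_3(M_A^{(m)};\Z)\longrightarrow H_2(Y;\Z)=\Z\longrightarrow0.
\]
The torsion subgroup of $H_3(M_A^{(m)};\Z)$ therefore has order $|\det(A^m-\mathrm{Id})|=|2-\tr A^m|$. This completes the proof of the Theorem.

\begin{remark}
By \cite{CG2} and \cite{KPT}, when $|\tr A|>2$ the manifold $M_A\times T^{n-7}$ is not homotopy equivalent to any closed manifold of nonnegative Ricci curvature or of almost nonnegative sectional curvature. We do not know whether monodromy of exponential growth also occurs for noncollapsed almost Ricci-flat manifolds of dimension five or six.
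\end{remark}

\end{document}
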